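# Random walk on the invasion cluster and the minimal spanning forest in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give independent uniform weights to the edges of the nearest neighbour lattice $\mathbb Z^d$ with $d\ge 11$, or of a sufficiently spread-out lattice with $d\ge 7$. We prove that the invasion percolation cluster has spectral dimension $\frac43$, the Alexander–Orbach value. We also prove that the minimal spanning forest has infinitely many trees, and that each has spectral dimension $\frac32$. As subsets of $\mathbb Z^d$, the cluster has dimension 4 and each tree has dimension 6.

**2020 MSC.** Primary 60K37; Secondary 60K35, 82B43.

**Keywords.** Invasion percolation, minimal spanning forest, incipient infinite cluster, random walk, spectral dimension.

## 1. Introduction

Fix $L\ge1$, and join $x,y\in\mathbb Z^d$ by an edge if $0<\|x-y\|_1\le L$. Give the edges independent weights $U_e$, uniform on $[0,1]$. The edges with $U_e\le p$ form bond percolation with parameter $p$, whose critical value we denote $p_c$.

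For an infinite connected subgraph $\Gamma$ containing $0$, let $Y$ be the continuous time simple random walk on $\Gamma$, and $q_t(x,y)$ its transition density with respect to the degree measure. The *spectral dimension* of $\Gamma$ is
$$d_s(\Gamma)=-2\lim_{t\to\infty}\frac{\log q_t(0,0)}{\log t},$$
when the limit exists.

Alexander and Orbach [AO] predicted $d_s=\frac43$ for percolation at criticality. This is usually interpreted by conditioning a critical cluster to be infinite, which gives the incipient infinite cluster (IIC). On a tree, Kesten [Ke] found the displacement exponent, and Barlow and Kumagai [BKu] obtained heat kernel bounds and $d_s=\frac43$. The same value was proved for high-dimensional oriented percolation in [BJKS], and for unoriented percolation in [KN1]. Scaling limits for large high-dimensional critical clusters, and for the walk on them, are now known as well [BH], [CCF].

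There is a second infinite critical cluster, which needs no conditioning. In *invasion percolation* [WW] one starts with a vertex $x$, and repeatedly adds the lightest new edge having an endpoint in the current graph. The limit is the *invasion cluster* $I(x)$. The edges which brought in a new vertex form the *invasion tree* of $x$. The union of all the invasion trees is the *minimal spanning forest* $\mathfrak F$. We write $I=I(0)$, and $T$ for the tree of $\mathfrak F$ containing $0$.

On a regular tree, $I$ has spectral dimension $\frac43$, although its law is singular with respect to that of the IIC [AGHS]. In the mean-field setting of the Poisson weighted infinite tree, $T$ has cubic volume growth [AB] and spectral dimension $\frac32$ [NT]. On $\mathbb Z^2$ the walk on $I$ is subdiffusive [DHS], and $\mathfrak F$ is connected [CCN].

Newman and Stein [NS] conjectured that $\mathfrak F$ has one tree if $d<8$ and infinitely many if $d>8$; the number of trees determines the number of ground states of their highly disordered spin glass. Jackson and Read [JR] argued that the change occurs at $d=6$. See also [LPS]. To our knowledge, disconnectedness of $\mathfrak F$ has not been proved for any $d$, and neither spectral dimension has been determined on a lattice with $d\ge2$. The invasion passes through slightly supercritical clusters at infinitely many levels, so results on the IIC do not transfer to it directly. (For recent work on the slightly supercritical phase, which we do not use, see [GHL].)

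Throughout the paper we assume that
$$L=1\text{ and }d\ge11,\qquad\text{or}\qquad d\ge7\text{ and }L\text{ is sufficiently large.}\tag{1.1}$$
Write $|x|=\|x\|_\infty$, $\Lambda(x,r)=\{y:|y-x|\le r\}$ and $\Lambda(r)=\Lambda(0,r)$. In the graph $\Gamma$, let $d_\Gamma$ be the graph distance, $B(r)$ the ball of radius $r$ about $0$, and $R$ the effective resistance.

**Theorem 1.1.** *Almost surely the following hold for $\Gamma=I$.*

*(a) $|B(r)|=r^{2+o(1)}$, $\;R(0,B(r)^c)=r^{1+o(1)}$ and $|I\cap\Lambda(r)|=r^{4+o(1)}$.*

*(b) $d_s(I)=\frac43$.*

*(c) $\sup_{s\le t}d_I(0,Y_s)=t^{1/3+o(1)}$ and $\sup_{s\le t}|Y_s|=t^{1/6+o(1)}$.*

**Theorem 1.2.** *Almost surely $\mathfrak F$ has infinitely many trees.*

This includes spread-out lattices with $d=7$, in agreement with the prediction of [JR].

**Theorem 1.3.** *Almost surely the following hold for $\Gamma=T$.*

*(a) $|B(r)|=r^{3+o(1)}$, $\;R(0,B(r)^c)=r^{1+o(1)}$ and $|T\cap\Lambda(r)|=r^{6+o(1)}$.*

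*(b) $d_s(T)=\frac32$.*

*(c) $\sup_{s\le t}d_T(0,Y_s)=t^{1/4+o(1)}$ and $\sup_{s\le t}|Y_s|=t^{1/8+o(1)}$.*

These theorems rest on an estimate of the rate at which the invasion becomes critical.

**Theorem 1.4.** *Let $p(n)$ be the largest weight accepted after the invasion has acquired $n$ vertices. Almost surely $p(n)-p_c=n^{-1/2+o(1)}$.*

To see where the exponents come from, note that the invasion swallows critical clusters whole, and that their sizes have tail $n^{-1/2}$. After $N$ of them it should have volume $N^2$, intrinsic diameter $N$ and Euclidean diameter $N^{1/2}$. It has used $N$ of its $N^2$ boundary edges, so it should now accept only weights below $p_c+O(1/N)$. The $N$ boundary edges which are this light form a two-dimensional set. A second invasion is four-dimensional and must hit this set in order to merge with the first. This accounts for the dimension $2+4=6$.

The main difficulty is to show that the invasion does find large clusters, although its own past obstructs it. We deal with this through a property of the critical configuration alone (Lemma 2.3): a cluster of size about $m$ has about $m^{1/2}$ edges leading to larger clusters. The exceptional probability is so small that the property holds simultaneously for all relevant clusters.

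Section 2 contains the estimates on critical clusters, and Section 3 applies them to the invasion. In Section 4 we bound the sizes of $I$ and $T$ in a box. Section 5 treats random walk on a deterministic graph, and Section 6 combines these results. The general strategy of following a minimal spanning tree through near-critical components was used for the complete graph in [ABR].

Constants $c,C$ may depend on $d$, $L$ and the small parameter $\delta$, and may change from line to line. Events $E_n$ hold *with overwhelming probability* (w.o.p.) in $n$ if $\mathbb P(E_n^c)=O(n^{-k})$ for every $k$. This property is preserved on intersecting over polynomially many translates, and over all dyadic scales above a fixed power of $n$. We use these facts without comment.

## 2. Critical clusters

Call an edge *$\varepsilon$-open* if $U_e\le p_c+\varepsilon$. The words *open*, *closed* and *cluster*, without a prefix, refer to $\varepsilon=0$. Let $\mathcal C(x)$ be the cluster of $x$, and $\Delta$ the degree of the lattice. An edge *meets* a set $S$ if it has an endpoint in $S$. We write $\partial S$ for the outer vertex boundary of $S$, and *off $S$* means in the lattice with $S$ deleted. Let $\tau_p(x)=P_p(0\leftrightarrow x)$ and $\tau=\tau_{p_c}$.

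We use the Harris and BK inequalities, and the following known consequences of (1.1). First, for $p\le p_c$,
$$\tau_p(x)\le C(1+|x|)^{2-d}\exp\big(-c(p_c-p)^{1/2}|x|\big).\tag{2.1}$$
This is proved in [HMS], building on [Ha], [HHS] and [FH]. It gives $\sum_x\tau_p(x)\le C/(p_c-p)$, the bound $\tau*\tau(x)\le C(1+|x|)^{4-d}$, and the triangle condition. Next (see [BA], [HH]),
$$cn^{-1/2}\le\mathbb P(|\mathcal C(0)|\ge n)\le Cn^{-1/2}.\tag{2.2}$$
So all clusters are finite, and $\mathbb E(|\mathcal C(0)|\wedge s)\le C\sqrt s$. By [Ai] (see also Section 4 of [KN2]), for $r,\lambda\ge1$,
$$\mathbb P\big(|\mathcal C(x)\cap\Lambda(y,r)|>\lambda r^4\big)\le Cr^de^{-c\lambda}.\tag{2.3}$$
Finally, let $G$ be any subgraph of the lattice, and $B_j$ the ball of radius $j\ge1$ about a vertex in the open part of $G$. By [KN1], uniformly in $G$,
$$\mathbb E|B_j|\le Cj,\qquad \mathbb P(B_j\ne B_{j-1})\le C/j.\tag{2.4}$$

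The first lemma collects consequences of these bounds slightly above $p_c$. The cutset argument in (c) is that of [NP] and [KN1].

**Lemma 2.1.** *Let $\varepsilon>0$ be small and $\ell=\lfloor1/\varepsilon\rfloor$. Let $B_j$ be the ball about $v$ in the $\varepsilon$-open part of a subgraph $G$. The following hold uniformly in $G$.*

*(a) The bounds (2.4) hold for $j\le\ell$. The $\varepsilon$-open component of $v$ has at least $\varepsilon^{-2}$ vertices with probability at most $C\varepsilon$.*

*(b) For $\delta>0$, w.o.p. in $\ell$, $B_\ell\subset\Lambda(v,\ell^{1/2+\delta})$.*

*(c) Let $0<\varepsilon'<\varepsilon$, and let $D$ be the set of vertices joined to infinity by $\varepsilon'$-open paths in $G$. For $\lambda\ge1$, the resistance in the $\varepsilon$-open part of $G$ satisfies*
$$\mathbb P\big(R(v,D)<\ell/\lambda\big)\le C\varepsilon'+\frac{C}{\lambda\ell}.$$

*Proof.* Thin the $\varepsilon$-open edges independently to parameter $p_c$, or to $p_c-\varepsilon$. A chosen geodesic of length at most $\ell$ survives with probability at least $c$, and if it survives it is still a geodesic. Thus (2.4) gives the first assertion of (a), and summing (2.1) gives (b). The probability in the second assertion of (a) is at most $\mathbb P(B_\ell\neq B_{\ell-1})+\varepsilon^2\mathbb E|B_\ell|\le C\varepsilon$.

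For (c), part (a) shows that $\mathbb P(z\in D)\le C\varepsilon'$ for each $z$. Suppose that $v\notin D$ and $B_\ell$ meets $D$. Follow a shortest path from $v$ to $D$, and let $(y,z)$ be its last edge. This edge has weight in $(p_c,p_c+\varepsilon]$. The path from $v$ to $y$ avoids $D$, so it is disjoint from an infinite $\varepsilon'$-open path starting at $z$. By the BK inequality,
$$\mathbb P(B_\ell\cap D\ne\emptyset)\le C\varepsilon'+C\varepsilon\varepsilon'\,\mathbb E|B_\ell|\le C\varepsilon'.$$

For $1\le j\le\ell/2$, let $\mathcal L_j$ be the set of $\varepsilon$-open edges leaving $B_{j-1}$ whose outer endpoint is joined to $B_\ell^c$ by an $\varepsilon$-open path avoiding $B_{j-1}$. These sets are disjoint, and each separates $v$ from $B_\ell^c$. Condition on $B_{j-1}$ and the edges meeting it, and apply (a) in $G\setminus B_{j-1}$. This gives $\mathbb E\sum_j|\mathcal L_j|\le C\ell^{-1}\mathbb E|B_\ell|\le C$. By the Nash-Williams and Cauchy–Schwarz inequalities,
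$$R(v,B_\ell^c)\ge\lfloor\ell/2\rfloor^2\Big/\sum_j|\mathcal L_j|.$$
Markov's inequality completes the proof. $\square$

**Lemma 2.2.** *Let $\delta>0$. W.o.p. in $n$, if $|\mathcal C(0)|\le n$ then every open self-avoiding path starting at $0$ has length less than $n^{1/2+\delta}$.*

*Proof.* Let $p=p_c-n^{-1/2}$, $\chi=\sum_x\tau_p(x)\le C\sqrt n$ and $\ell=\lceil n^{1/2+\delta}\rceil$. We first work at parameter $p$. Each choice of $k$ edges on an open self-avoiding path from $0$ gives directed edges $(a_1,b_1),\dots,(a_k,b_k)$ for which
$$\{0\leftrightarrow a_1\},\ \{b_1\leftrightarrow a_2\},\ \dots,\ \{b_{k-1}\leftrightarrow a_k\}$$
occur disjointly. The expected number of such sequences is at most $(\Delta\chi)^k$. Taking $k=\lfloor\ell/(e\Delta\chi)\rfloor\ge cn^\delta$, a path of length $\ell$ exists with $P_p$-probability at most $(\Delta\chi)^k/\binom\ell k\le e^{-k}$.

The exceptional event in the lemma is decided by an exploration which queries at most $\Delta n$ edges. For this exploration, the likelihood ratio of $P_{p_c}$ to $P_p$ has second moment at most $(1+C/n)^{\Delta n}\le C$ under $P_p$. By Cauchy–Schwarz the event has $P_{p_c}$-probability at most $Ce^{-k/2}$. $\square$

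The next lemma is the main result of this section. Its proof uses a field of green vertices, as in [BA].

**Lemma 2.3.** *Let $0<\delta<1/24$. W.o.p. in $m$, if $m^{1-\delta}\le|\mathcal C(0)|<m$ then at least $m^{1/2-6\delta}$ edges join $\mathcal C(0)$ to clusters of size at least $m$.*

*Proof.* Put $\lambda=m^\delta$. By (2.3) we may condition on $\mathcal C(0)=S$, where
$$m/\lambda\le|S|<m,\qquad |S\cap\Lambda(y,r)|\le\lambda r^4\quad\text{for all }y\text{ and all }r\ge1.$$
The configuration off $S$ is then ordinary critical percolation. Summing over dyadic annuli, and using $d\ge7$, we obtain
$$\sup_y\sum_{v\in S}\tau(v-y)\le C\lambda,\qquad \sum_{w,w'\in\partial S}\tau*\tau(w-w')\le C|S|\lambda m^{1/4}.\tag{2.5}$$
For the second bound, the annulus of radius $r$ about $w$ contributes at most $Cr^{-3}(\lambda r^4\wedge m)$.

*Step 1: a first moment bound.* Let $h=\eta/(\lambda^2m)$, where $\eta>0$ is a small constant. Colour vertices green independently with probability $h$. Let $M$ be the probability that, in unconditioned percolation, $0$ is joined to a green vertex. By (2.2), $c\sqrt h\le M\le C\sqrt h$. Let $a(w)$ be the probability that $w$ is joined to a green vertex off $S$; thus $a(w)\le M$.

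In unconditioned percolation, split an open self-avoiding path from $v\in S$ to a green vertex at its last visit to $S$. The BK inequality gives
$$M\le\sum_{y\in S}\tau(v-y)\Big(h+\sum_{w\sim y,\ w\notin S}a(w)\Big).$$
Sum over $v\in S$ and use (2.5). Since $\lambda h=o(M)$, we get $\sum_{w\in\partial S}a(w)\ge c|S|M/\lambda$.

In any subgraph, the probability that the cluster of a given vertex has fewer than $m$ vertices and contains a green one is at most $\gamma:=h\,\mathbb E(|\mathcal C(0)|\wedge m)$. We have $\gamma\le C\sqrt\eta\,M/\lambda$. So we can fix $\eta$ such that
$$X:=\sum_{w\in\partial S}(a(w)-\gamma)\ge c|S|M/\lambda.\tag{2.6}$$

*Step 2: an exponential bound.* For $W\subset\partial S$ set
$$\phi(W)=\sum_{w\in W}(a(w)-\gamma)-M\sum_{w,w'\in W,\ w\ne w'}\tau*\tau(w-w').$$
We claim that, given $\mathcal C(0)=S$,
$$\mathbb P\big(|\mathcal C(w)|<m\text{ for all }w\in W\big)\le e^{-\phi(W)}.\tag{2.7}$$

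List $W$ as $w_1,w_2,\dots$. Let $E_i$ be the event that $|\mathcal C(w_j)|<m$ for all $j<i$, and let $D_i$ be the union of these clusters. For a fixed set $D$, the BK inequality shows that $w$ is joined to a green vertex off $S\cup D$ with probability at least $a(w)-M\sum_{y\in D}\tau(w-y)$. Hence, given the clusters of $w_1,\dots,w_{i-1}$, the probability that $|\mathcal C(w_i)|\ge m$ is at least
$$a(w_i)-\gamma-M\sum_{y\in D_i}\tau(w_i-y).$$
(If $w_i\in D_i$ this expression is negative.) Since $E_i$ is decreasing, the Harris inequality gives $\mathbb P(y\in D_i\mid E_i)\le\sum_{j<i}\tau(y-w_j)$. Therefore
$$\mathbb P(E_{i+1}^c\mid E_i)\ge a(w_i)-\gamma-M\sum_{j<i}\tau*\tau(w_i-w_j).$$
Using $1-x\le e^{-x}$ and multiplying over $i$ proves (2.7).

*Step 3: splitting the boundary.* Let $k=\lfloor m^{1/2}\lambda^{-4}\rfloor$. By (2.6), $|\partial S|\ge c|S|/\lambda\ge k$. Partition $\partial S$ uniformly at random into $k$ classes whose sizes differ by at most one. Two given points share a class with probability at most $2/k$. By (2.5), the expected sum of $\phi$ over the classes is at least
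$$X-C|S|M\lambda^5m^{-1/4}\ge X/2,$$
because $\delta<1/24$. Fix a partition for which the sum is at least $X/2$.

Every class has $\phi(W)\le M|W|\le CM|S|/k$. By (2.6), at least $ck/\lambda$ classes must therefore satisfy $\phi(W)\ge X/(4k)$. Also $X/(4k)\ge c\lambda$. By (2.7), w.o.p. each of these classes contains a vertex whose cluster has size at least $m$. Since $ck/\lambda\ge m^{1/2-6\delta}$ for large $m$, the lemma follows. $\square$

## 3. The invasion

Once the invasion enters a cluster, it adds all the open edges of that cluster before any closed edge. We can therefore follow it one cluster at a time.

Starting from $x$, put $v_0=x$, $S_{-1}=\emptyset$ and $S_0=\mathcal C_0=\mathcal C(x)$. At *step* $i\ge1$, let $e_i$ be the lightest edge leaving $S_{i-1}$ and $v_i$ its outer endpoint, and set
$$\mathcal C_i=\mathcal C(v_i),\qquad S_i=S_{i-1}\cup\mathcal C_i,\qquad u_i=U_{e_i}-p_c>0.$$
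Between $e_i$ and $e_{i+1}$ the invasion adds the open edges of $\mathcal C_i$, and possibly some closed edges inside $S_i$ which are lighter than $e_{i+1}$. The invasion tree consists of the edges $e_i$ and an open spanning tree of each $\mathcal C_i$. Define
$$\sigma(m)=\min\{i\ge0:|\mathcal C_i|\ge m\}.$$
We take $x=0$ unless another starting point is indicated. Note that, given $S_{i-1}$ and the weights of the edges meeting it, $v_i$ is determined and the weights off $S_{i-1}$ are independent and uniform.

**Lemma 3.1.** *Fix $\delta>0$ and $K<\infty$. The following hold w.o.p. in $n$, uniformly in $s\in[1,n]$ and $\varepsilon\in[n^{-2},1]$.*

*(a) For all $0\le i\le j\le n^K$, $\ \sum_{l=i}^j(|\mathcal C_l|\wedge s)\le C(j-i+1)\sqrt s+n^\delta s$.*

*(b) For all $i$, at most $C\varepsilon|S_i|+n^\delta$ of the closed edges meeting $S_i$ are $\varepsilon$-open.*

*(c) For all $i<\sigma(n)$, if at least $n^\delta/\varepsilon$ edges join $S_i$ to clusters of size at least $n$, then one of them is $\varepsilon$-open.*

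*Proof.* Given the past, $|\mathcal C_l|$ is stochastically dominated by $|\mathcal C(0)|$. So the conditional mean of $\exp((|\mathcal C_l|\wedge s)/s)$ is at most $\exp(C/\sqrt s)$, and Markov's inequality gives (a).

Now condition on which edges are open. List the closed edges in the order in which they first meet some $S_i$, breaking ties by a fixed rule. An edge is listed before its weight is inspected, so the weights in the list are independent and uniform on $(p_c,1]$. The closed edges meeting $S_i$ form an initial segment of length at most $\Delta|S_i|$. A Chernoff bound, summed over all initial segments, gives (b).

The weights are also independent and uniform in the sublist of edges which meet a cluster of size at least $n$. The edges in (c) form an initial segment of this sublist, so (c) fails with probability at most $\exp(-n^\delta)$. $\square$

We need a crude bound to start an induction. The argument is of the kind used in [CCN].

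**Lemma 3.2.** *W.o.p. in $m$, $\sigma(m)<\infty$ and $S_{\sigma(m)-1}\cup\{v_{\sigma(m)}\}\subset\Lambda(m^{d+4})$.*

*Proof.* Let $\pi_m$ be the probability that $0$ belongs to an open connected graph with $m$ vertices contained in $\{y:y_1\ge0\}$. If $|\mathcal C(0)|\ge m$, choose an open connected graph with $m$ vertices containing $0$, and a vertex of it with least first coordinate. A union bound over this vertex, with (2.2), gives $\pi_m\ge m^{-d-1}$ for large $m$.

Let $z_j$ be the first invaded vertex outside $\Lambda(jLm)$. It is determined by the edges meeting that box, and it lies on the boundary of a coordinate half-space disjoint from the box. Given those edges, with probability $\pi_m$ the vertex $z_j$ belongs to an open connected graph with $m$ vertices in this half-space. This event is determined by the edges meeting $\Lambda((j+1)Lm)$. So, with probability at least $1-e^{-m}$, it occurs for some $j\le m^{d+2}$. All clusters invaded before $\mathcal C(z_j)$ lie in $\Lambda(jLm)$, and the lemma follows. $\square$

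**Proposition 3.3.** *For each $\delta>0$ the following hold w.o.p. in $m$.*

*(a) $u_i\le m^{-1/2+\delta}$ for all $i>\sigma(m)$.*

*(b) $\sigma(m)\le m^{1/2+\delta}$ and $|S_{\sigma(m)-1}|\le m^{1+\delta}$.*

*(c) $S_{\sigma(m)-1}$ has diameter at most $m^{1/2+\delta}$ in the invasion tree.*

*(d) $S_{\sigma(m)-1}\cup\{v_{\sigma(m)}\}\subset\Lambda(m^{1/4+\delta})$.*

*Proof.* We may assume $\delta<1/100$, and it is enough to prove each bound with a fixed multiple of $\delta$ in the exponent.

(a) Let $n=2^jm$ with $j\ge1$. By Lemma 2.3, w.o.p. in $n$, every cluster meeting $\Lambda(n^{d+4})$ with size in $[n/2,n)$ has at least $n^{1/2-\delta/2}$ edges to clusters of size at least $n$. Given the open edges, the weights of closed edges are independent and uniform on $(p_c,1]$. So, w.o.p., each of these clusters has such an edge which is $n^{-1/2+\delta}$-open.

Suppose this holds for all $j\ge1$. The larger cluster so reached has size in $[n'/2,n')$ for some $n'=2^{j'}m\ge2n$, and it meets $\Lambda(n^{d+4}+Ln)\subset\Lambda((n')^{d+4})$. We can therefore continue indefinitely. By Lemma 3.2 we can start from $\mathcal C_{\sigma(m)}$, which is thus joined to infinity by an $m^{-1/2+\delta}$-open path. This path leaves $S_i$ for every $i\ge\sigma(m)$, which proves (a).

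(b) For large $n$ set
$$\varepsilon=n^{-1/2+\delta},\quad\varepsilon'=n^{-1/2-\delta},\quad s=n^{1-3\delta},\quad\sigma=\sigma(n),\quad V=|S_{\sigma-1}|.$$
The estimates which follow hold w.o.p. in $n$. By Lemma 3.2, $\sigma$ is at most a fixed power of $n$. Part (a), applied with $n/2$ and $\delta/2$, and Lemma 3.1(b) give
$$\sigma\le\sigma(n/2)+C\varepsilon V+n^\delta.\tag{3.1}$$

Let $j$ be the largest index in $[1,\sigma]$ with $u_j>\varepsilon'$, or $j=0$ if there is none. No edge leaving $S_{j-1}$ is $\varepsilon'$-open. By Lemma 3.1(c), fewer than $n^{1/2+2\delta}$ edges join $S_{j-1}$ to clusters of size at least $n$. By Lemmas 2.3 and 3.2, each cluster in $S_{j-1}$ of size at least $s$ supplies at least $n^{1/2-18\delta}$ such edges. So there are at most $n^{20\delta}$ of these clusters. Bounding the other clusters by Lemma 3.1(a),
$$|S_{j-1}|\le n^{1+20\delta}+C\sigma\sqrt s+n^\delta s.$$

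The edges $e_{j+1},\dots,e_\sigma$ are $\varepsilon'$-open, so $\sigma-j\le C\varepsilon'V+n^\delta$. Another application of Lemma 3.1(a) gives
$$V-|S_{j-1}|\le C(\sigma-j)\sqrt n+n^{1+\delta}\le Cn^{-\delta}V+Cn^{1+\delta}.$$
Hence $V\le Cn^{1+20\delta}+C\sigma\sqrt s$. Substituting in (3.1), and using $\varepsilon\sqrt s=n^{-\delta/2}$, we obtain
$$\sigma(n)\le(1+Cn^{-\delta/2})\,\sigma(n/2)+Cn^{1/2+21\delta}.\tag{3.2}$$

Let $\alpha=1/(5d(d+4))$, and choose $n_0\in[m^\alpha,2m^\alpha)$ so that $m/n_0$ is a power of two. By Lemma 3.2, w.o.p.,
$$\sigma(n_0)\le m^{1/4},\qquad S_{\sigma(n_0)-1}\subset\Lambda(m^{1/4}).\tag{3.3}$$
Iterating (3.2) over $n=2n_0,4n_0,\dots,m$ gives $\sigma(m)\le Cm^{1/2+21\delta}$. The volume bound now follows from Lemma 3.1(a) with $s=m$.

(c) By Lemma 2.2, w.o.p., every open self-avoiding path in a cluster $\mathcal C\subset\Lambda(m^{d+4})$ has length at most $m^\delta|\mathcal C|^{1/2}$. (For $|\mathcal C|\le m^\delta$ this is trivial.) A path in the invasion tree crosses each cluster at most once. So the diameter is at most $2m^\delta\sum_{i<\sigma(m)}|\mathcal C_i|^{1/2}$.

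By Lemma 3.1(a), at most $C\sigma(m)s^{-1/2}+m^\delta$ of these clusters have size at least $s$. Summing over dyadic $s\le m$,
$$\sum_{i<\sigma(m)}|\mathcal C_i|^{1/2}\le C\sigma(m)\log m+Cm^{1/2+\delta},$$
and (c) follows from (b).

(d) The path in the invasion tree from $0$ to a vertex of $S_{\sigma(m)-1}$ visits clusters in increasing order of index. Its part in $S_{\sigma(n_0)-1}$ is controlled by (3.3).

For $n=2n_0,\dots,m$, consider its part in the clusters with index in $[\sigma(n/2),\sigma(n))$. By (a), (c) and Lemma 3.2, this is an $n^{-1/2+\delta}$-open path in $\Lambda(n^{d+4})$ of length at most $n^{1/2+\delta}$. Cut it into at most $Cn^{2\delta}$ pieces of length at most $\lfloor n^{1/2-\delta}\rfloor$. By Lemma 2.1(b), w.o.p. each piece has displacement at most $n^{1/4}$. Consecutive parts are joined by single edges, so summing over $n$ bounds the total displacement by $Cm^{1/4+2\delta}$. $\square$

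**Corollary 3.4.** *Almost surely, as $N\to\infty$,*
$$|S_N|=N^{2+o(1)},\qquad \sup_{i>N}u_i=N^{-1+o(1)},\qquad S_N\subset\Lambda(N^{1/2+o(1)}),$$
*and $S_N$ has diameter at most $N^{1+o(1)}$ in the invasion tree.*

*Proof.* By (2.2) and stochastic domination, $\mathbb P(\sigma(m)\le m^{1/2-\delta})\le Cm^{-\delta}$. Borel–Cantelli along powers of two, with Proposition 3.3(b), gives $\sigma(m)=m^{1/2+o(1)}$. Since $|S_{\sigma(m)}|\ge m$, Proposition 3.3 now gives everything except the lower bound on $\sup_{i>N}u_i$.

For that, note that $e_{N+1},\dots,e_{2N}$ are $N$ closed edges meeting $S_{2N}$. By Lemma 3.1(b), for large $N$ fewer than $N$ such edges are $N^{-1-\delta}$-open. $\square$

## 4. The cluster and the tree in a box

We estimate the probability that a vertex is invaded by tracing its ancestry back to the last cluster in which it made a long displacement. The number of candidates for this cluster is bounded by Proposition 3.3. The short displacements which follow it will have a summable kernel.

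Fix a small $\delta>0$ and a large $m_0$. For $k\ge0$ set
$$m_k=2^km_0,\qquad b_k=m_k^{1/4},\qquad\rho_k=m_k^{1/4-\delta},\qquad N_k=m_k^{1/2+\delta}.$$
Let $\varepsilon_0=1$, and $\varepsilon_k=m_k^{-1/2+\delta}$ for $k\ge1$.

For the invasion from $x$, the *rank* of step $i$ is the least $k$ with $i\le\sigma(m_k)$. Let $\mathcal G_x$ be the event that, for every $k$, each step $i$ of rank $k$ satisfies
$$i\le N_k,\qquad v_i\in\Lambda(x,m_k^{1/4+\delta}),\qquad\text{and, if }k\ge1,\quad u_i\le\varepsilon_k.$$
By Proposition 3.3, $\mathcal G_x$ holds w.o.p. in $m_0$.

Let $y\in I(x)$. The path from $x$ to $y$ in the invasion tree crosses clusters $\mathcal C_{i_0},\dots,\mathcal C_{i_n}$, where $0=i_0<\dots<i_n$. It enters $\mathcal C_{i_l}$ at $v_{i_l}$, and its last vertex there is denoted $z_l$. Call the crossing *long* if step $i_l$ has rank $0$, or if it has rank $k\ge1$ and $|z_l-v_{i_l}|>\rho_k$. The *type* of $y$ is the rank of the last long crossing.

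A *hop* consists, for some $k\ge1$, of an edge with weight in $(p_c,p_c+\varepsilon_k]$ followed by an open path with displacement at most $\rho_k$. The corresponding kernel is
$$\kappa(z)=\sum_{k\ge1}\varepsilon_k\sum_{w\sim0}\tau(z-w)1_{\{|z-w|\le\rho_k\}}.$$
By (2.1), $\|\kappa\|_1\le C\sum_k\varepsilon_k\rho_k^2\le Cm_0^{-\delta}\le\frac12$, the sum being over $k\ge1$. So $\Pi=\sum_{n\ge0}\kappa^{*n}$ satisfies $\|\Pi\|_1\le2$. Finally put
$$a_k=m_0^dm_k^{2d\delta},\qquad F_k(z)=a_k(|z|+b_k)^{2-d}.$$

**Lemma 4.1.** *Let $Z$ be empty, or equal to $S_N(0)$ for a fixed $N$. Let $\mathcal H$ be generated by $Z$ and the weights of the edges meeting it. Let $H_k(x,y)$ be the event that $\mathcal G_x$ holds, that $y\in S_j(x)$ for some $j$ with $S_j(x)\cap Z=\emptyset$, and that $y$ has type $k$. Then*
$$\mathbb P(H_k(x,y)\mid\mathcal H)\le CN_k\,(F_k*\Pi)(y-x).$$

*Proof.* Suppose that $H_k(x,y)$ holds, and let $i$ be the index of the last long crossing. Then $i\le N_k$ and $v_i\in\Lambda(x,m_k^{1/4+\delta})$. There is a self-avoiding path from $v_i$ to $y$, off $Z\cup S_{i-1}(x)$, which consists of an open path to some vertex $z$ followed by $n\ge0$ hops. If $k\ge1$ then $|z-v_i|>\rho_k$.

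These restrictions imply
$$\tau(z-v_i)\le CF_k(z-x).$$
Indeed, $|z-x|+b_k\le3m_k^{2\delta}|z-v_i|$ if $k\ge1$, while $|z-x|+b_0\le3m_0(1+|z-v_i|)$ if $k=0$.

Now fix $i\le N_k$, and condition on $\mathcal H$, on $S_{i-1}(x)$, and on the weights of the edges meeting $S_{i-1}(x)$. This determines $v_i$, and leaves the weights off $Z\cup S_{i-1}(x)$ independent and uniform. Specify $z$, and for each hop its rank, closed edge and endpoint. The open pieces of the path are disjoint and do not use the specified closed edges. Independence and the BK inequality bound the probability by the product of the corresponding factors $\varepsilon$ and $\tau$. Summing over the specified data gives at most $C(F_k*\Pi)(y-x)$, and we then sum over $i$. $\square$

**Proposition 4.2.** *For each $\delta>0$ and all $r\ge1$,*
$$\sup_w\mathbb E|I\cap\Lambda(w,r)|\le Cr^{4+\delta},\tag{4.1}$$
$$\mathbb E|T\cap\Lambda(r)|\le Cr^{6+\delta}.\tag{4.2}$$

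*Proof.* We may assume that $(8d+9)\delta<1$ and that $r$ is large. It is again enough to obtain a fixed multiple of $\delta$ in the exponents. Take $m_0=r^\delta$, so that $|\Lambda(r)|\,\mathbb P(\mathcal G_0^c)\le1$. We use the elementary bound
$$\sum_{z\in\Lambda(w,r)}(|z|+b)^{2-d}\le Cr^d(|w|+b+r)^{2-d},\qquad b\ge1.\tag{4.3}$$

Apply Lemma 4.1 with $Z=\emptyset$. Since $N_ka_k=r^{d\delta}b_k^{2+(8d+4)\delta}$, and $b_k$ grows geometrically,
$$\mathbb E|I\cap\Lambda(w,r)|\le1+C\sum_kN_ka_kr^d(b_k+r)^{2-d}\le Cr^{4+(9d+4)\delta}.$$
This proves (4.1). Writing $g(y)=\mathbb P(y\in I)$, and summing (4.1) over dyadic annuli, we deduce that
$$\sup_w\sum_yg(y)(|y-w|+s)^{2-d}\le Cs^{6-d+\delta},\qquad s\ge1.\tag{4.4}$$

We turn to (4.2). Since critical clusters are finite, every tree of $\mathfrak F$ has one end, by Theorem 1.1 of [LPS]. The invasion tree of $x$ is an infinite subtree of $\mathfrak F$, so it contains the ray from $x$. Hence $x\in T$ implies that $I(x)$ meets $I$. By monotone convergence it is enough to bound $\sum_{x\in\Lambda(r)}\mathbb P(I(x)\cap Z\ne\emptyset)$ for $Z=S_N(0)$, uniformly in $N$.

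For $y\notin Z$ let $J_k(y)$ be the number of $\varepsilon_k$-open edges from $y$ to $Z$, and set $J_k=0$ on $Z$. This is $\mathcal H$-measurable. Such an edge is closed, and enters the list in the proof of Lemma 3.1 when its endpoint in $Z$ is invaded. Therefore
$$\mathbb EJ_k(y)\le C\varepsilon_k\sum_{z\sim y}g(z).\tag{4.5}$$

Suppose that $x\notin Z$, that $\mathcal G_x$ holds, and that the invasion from $x$ first enters $Z$ at step $j$. As $Z$ is a union of clusters, it enters through the edge $e_j$, from a vertex $y\in S_{j-1}(x)$. If $y$ has type $k$ then step $j$ has rank at least $k$, so $J_k(y)\ge1$. By Lemma 4.1,
$$\mathbb P(I(x)\cap Z\ne\emptyset)\le g(x)+\mathbb P(\mathcal G_x^c)+C\sum_kN_k\sum_y\mathbb EJ_k(y)\,(F_k*\Pi)(y-x).$$

Sum over $x\in\Lambda(r)$, and use (4.3), (4.4), (4.5) and $\|\Pi\|_1\le2$. Since $N_k\varepsilon_ka_k\le r^{(d+1)\delta}b_k^{(8d+8)\delta}$, the sum is at most
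$$Cr^{4+\delta}+C\sum_kN_k\varepsilon_ka_k\,r^d(b_k+r)^{6-d+\delta}\le Cr^{6+(9d+10)\delta}.$$
The series converges because $d\ge7$. $\square$

## 5. Heat kernel estimates on graphs

This section is deterministic. It is a version, at the level of exponents, of the volume and resistance method of [BKu] and [BJKS].

**Proposition 5.1.** *Let $\Gamma$ be an infinite connected subgraph of the lattice containing $0$, and let $\beta\ge1$. Suppose that $|\Gamma\cap\Lambda(r)|\le r^{2\beta+o(1)}$, and that there are finite vertex sets $A_N\ni0$ with*
$$|A_N|=N^{\beta+o(1)},\qquad A_N\subset B(N^{1+o(1)})\cap\Lambda(N^{1/2+o(1)}),\qquad R(0,A_N^c)\ge N^{1-o(1)}.\tag{5.1}$$
*Then*
$$|B(r)|=r^{\beta+o(1)},\quad R(0,B(r)^c)=r^{1+o(1)},\quad|\Gamma\cap\Lambda(r)|=r^{2\beta+o(1)},\quad d_s(\Gamma)=\frac{2\beta}{\beta+1},$$
*and almost surely*
$$\sup_{s\le t}d_\Gamma(0,Y_s)=t^{1/(\beta+1)+o(1)},\qquad\sup_{s\le t}|Y_s|=t^{1/(2\beta+2)+o(1)}.$$

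*Proof.* Resistance is at most distance, so for each $\delta>0$ and large $N$ we have $B(N^{1-\delta})\subset A_N\subset B(N^{1+\delta})$. This gives the first two assertions. It also gives $B(r^{2-\delta})\subset\Lambda(r)$ for large $r$, and hence the third.

Let $\mu$ be the degree measure and $V(r)=\mu(B(r))$. Theorem 4.1 of [BKu] states that $q_{2rV(r)}(0,0)\le2/V(r)$. Since $q_t(0,0)$ is decreasing in $t$,
$$q_t(0,0)\le t^{-\beta/(\beta+1)+o(1)}.\tag{5.2}$$

Let $\zeta_r$ be the exit time from $B(r)$, and $l_t=\mu_0^{-1}\int_0^t1_{\{Y_s=0\}}\,ds$. Then $l_{\zeta_r}$ is exponential with mean $R(0,B(r)^c)$, while $E^0l_t\le t^{1/(\beta+1)+o(1)}$ by (5.2). For $t=r^{(\beta+1)(1-3\delta)}$ it follows that
$$P^0(\zeta_r\le t)\le P^0(l_{\zeta_r}\le r^{1-2\delta})+P^0(l_t>r^{1-2\delta})\le r^{-\delta+o(1)}.\tag{5.3}$$
By Cauchy–Schwarz, $q_{2t}(0,0)\ge P^0(Y_t\in B(r))^2/V(r)\ge1/(4V(r))$ for large $r$. Together with (5.2), this determines $d_s(\Gamma)$.

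The mean exit time from a finite set $A\ni0$ is at most $R(0,A^c)\mu(A)$. So $E^0\zeta_r\le r^{\beta+1+o(1)}$. With (5.3), Borel–Cantelli along powers of two gives $\zeta_r=r^{\beta+1+o(1)}$ almost surely.

The exit time from $\Lambda(r)$ is at least $\zeta_{r^{2-\delta}}$. For large $r$ the ball $B(r^{2+\delta})$ has more vertices than $\Gamma\cap\Lambda(r)$, so $R(0,\Gamma\setminus\Lambda(r))\le r^{2+\delta}$. The mean exit time from $\Lambda(r)$ is therefore at most $r^{2\beta+2+\delta+o(1)}$. Hence this exit time is $r^{2\beta+2+o(1)}$ almost surely. Inverting the two exit time estimates completes the proof. $\square$

## 6. Random walk on the invasion cluster and on the forest

*Proof of Theorem 1.4.* If $|S_{N-1}|<n\le|S_N|$, then $p(n)-p_c$ lies between $\sup_{i>N}u_i$ and $\sup_{i\ge N}u_i$. The result follows from Corollary 3.4. $\square$

*Proof of Theorem 1.2.* By ergodicity the number of trees is almost surely constant. Suppose that it equals $k<\infty$. By Cauchy–Schwarz, at least $|\Lambda(r)|^2/k$ ordered pairs of vertices of $\Lambda(r)$ lie in a common tree. Translation invariance gives $\mathbb E|T\cap\Lambda(2r)|\ge|\Lambda(r)|/k$. Since $d\ge7$, this contradicts (4.2). $\square$

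For the remaining theorems we construct the sets in (5.1). Let $\nu(N)$ be the index $i>N$ at which $u_i$ is largest. By Corollary 3.4 it exists, and almost surely
$$\nu(N)=N^{1+o(1)},\qquad u_{\nu(N)}=N^{-1+o(1)}.\tag{6.1}$$
Write $\nu=\nu(N)$. Every edge invaded after $e_\nu$ is lighter than $e_\nu$, and every other edge leaving $S_{\nu-1}$ is heavier. So $e_\nu$ is the only edge of $I$ which leaves $S_{\nu-1}$, and the part of $I$ outside $S_{\nu-1}$ is connected and $u_\nu$-open. Such edges are known as *outlets*.

**Lemma 6.1.** *Almost surely the resistance in $I$ satisfies $R(0,v_{\nu(N)})\ge N^{1-o(1)}$.*

*Proof.* Let $\varepsilon=N^{-1+\delta}$, $\varepsilon'=N^{-1-2\delta}$ and $\lambda=N^{3\delta}$. For each $i\le N^{1+\delta}$, condition on the past and apply Lemma 2.1(c) to $v_i$ in the lattice off $S_{i-1}$. The sum of the exceptional probabilities is at most $CN^{-\delta}$. So, almost surely, none of the exceptional events occurs when $N$ is a large power of two.

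Put $\nu=\nu(N)$ and $\nu'=\nu(N^{1+3\delta})$. By (6.1), for large $N$ we have $\nu\le N^{1+\delta}<\nu'$, $u_\nu\le\varepsilon$ and $u_{\nu'}\le\varepsilon'$. The part of $I$ outside $S_{\nu-1}$ is thus $\varepsilon$-open, and $v_{\nu'}$ is joined to infinity by an $\varepsilon'$-open path off $S_{\nu-1}$. The series law and Rayleigh monotonicity give
$$R(0,v_{\nu'})\ge R(v_\nu,v_{\nu'})\ge cN^{1-4\delta}.$$
Since $R(0,v_{\nu(N)})$ is nondecreasing in $N$, and $\delta$ is arbitrary, the lemma follows. $\square$

*Proof of Theorem 1.1.* Take $A_N=S_{\nu(N)-1}$. Then $R(0,A_N^c)=R(0,v_{\nu(N)})$, so Corollary 3.4, (6.1) and Lemma 6.1 give (5.1) with $\beta=2$. By (4.1) and Borel–Cantelli along powers of two, $|I\cap\Lambda(r)|\le r^{4+o(1)}$. Now apply Proposition 5.1. $\square$

For the forest, let $P_N$ be the component of $0$ in $T$ after $e_{\nu(N)}$ is removed. The other component is infinite and $T$ has one end, so $P_N$ is finite. The sets $P_N$ increase with $N$.

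**Lemma 6.2.** *Almost surely $P_N\subset B(N^{1+o(1)})\cap\Lambda(N^{1/2+o(1)})$, where the ball is taken in $T$, and $|P_N|\ge N^{3-o(1)}$.*

*Proof.* Let $\delta$ be small and $m=N^{2+5\delta}$. Almost surely, for all large $N$, the conclusions of Proposition 3.3 hold for the invasion from every $x\in\Lambda(N)$. By (6.1) we also have $u_{\nu(N)}>m^{-1/2+\delta}$.

Let $a$ be the endpoint of $e_{\nu(N)}$ in $P_N$, and let $x\in P_N\cap\Lambda(N)$. The invasion tree of $x$ must leave $P_N$ through this closed edge, say at step $j$. By Proposition 3.3(a), $j\le\sigma(m)$ for the invasion from $x$. Parts (c) and (d) then give
$$d_T(x,a)\le m^{1/2+\delta},\qquad|x-a|\le m^{1/4+\delta}.$$
This applies in particular to $x=0$, so $P_N\cap\Lambda(N)\subset\Lambda(2m^{1/4+\delta})$. Since $P_N$ is connected and $2m^{1/4+\delta}+L<N$, it follows that $P_N\subset\Lambda(N)$. The displayed bounds therefore hold throughout $P_N$, which proves the first assertion.

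For the second, let $\varepsilon=N^{-1+\delta}$. Call a directed edge $e=(a,b)$ *special* if $p_c<U_e\le p_c+\varepsilon$, and the following exist disjointly, without using $e$:

- an $\varepsilon$-open connected graph containing $a$ with at least $\varepsilon^{-2}$ vertices;
- an infinite $\varepsilon$-open path starting at $b$.

By Lemma 2.1(a) and the BK inequality, a given edge is special with probability at most $C\varepsilon^3$.

Let $Q_N$ count the special edges $(a,b)$ of $\mathfrak F$ for which the component of $a$, after removal of the edge, contains $0$ and has at most $N^{3-4\delta}$ vertices. Translating $a$ to the origin, we obtain
$$\mathbb EQ_N\le\Delta\cdot N^{3-4\delta}\cdot C\varepsilon^3\le CN^{-\delta}.$$
So almost surely $Q_N=0$ when $N$ is a large power of two.

Let $\nu=\nu(N)$ and $\nu'=\nu(N^{1+3\delta})$. For large $N$ the set $S_{\nu'-1}\setminus S_{\nu-1}$ is connected by $\varepsilon$-open edges and contains the inner endpoint of $e_{\nu'}$. By Corollary 3.4 it has more than $\varepsilon^{-2}$ vertices. Also $v_{\nu'}$ is joined to infinity by an $\varepsilon$-open path off $S_{\nu'-1}$. Thus $e_{\nu'}$ is special, and so $|P_{N^{1+3\delta}}|>N^{3-4\delta}$ when $N$ is a large power of two. Monotonicity in $N$ completes the proof. $\square$

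*Proof of Theorem 1.3.* By (4.2) and Borel–Cantelli, $|T\cap\Lambda(r)|\le r^{6+o(1)}$. With Lemma 6.2 this gives $|P_N|=N^{3+o(1)}$.

Only one edge of $T$ leaves $P_N$, so the resistance in $T$ from $0$ to $P_N^c$ equals $d_T(0,v_{\nu(N)})$. The path realising this distance lies in the invasion tree of $0$, and hence in $I$. By Lemma 6.1 its length is at least $N^{1-o(1)}$. Thus $A_N=P_N$ satisfies (5.1) with $\beta=3$, and Proposition 5.1 completes the proof. $\square$

**Remark.** These arguments determine exponents only. They do not give bounds up to powers of $\log\log t$, such as those in [BKu] for the IIC on a tree. Nor do they address the connectedness of $\mathfrak F$ for $3\le d\le6$.
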